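# Determinants of random surfaces: reflection positivity and the central charge of Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We weight a Liouville quantum gravity surface of matter central charge $\mathbf c$ by the power $N/2$ of the determinant of its own Laplacian, cut off at a fixed quantum scale in a coordinate-independent way. For every positive integer $N$ and all sufficiently negative $\mathbf c$, we show that the weighted surface has a critical point, at which its conformal factor scales to the Gaussian free field of Liouville quantum gravity with central charge exactly $\mathbf c-N$. This establishes the David–Distler–Kawai ansatz for an interacting model with no known exact solution.

## 1 Introduction

### 1.1 Overview

Polyakov [Pol] described a random surface carrying matter of central charge $\mathbf c$ by the weight $(\det\Delta)^{-\mathbf c/2}$. Following [KPZ], David [Dav] and Distler and Kawai [DK] proposed that the logarithm of its conformal factor is, on large scales, $1/Q$ times a Gaussian free field (GFF), where
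$$\mathbf c=25-6Q^2. \tag{1.1}$$
The mathematical theory of Liouville quantum gravity (LQG) takes this *DDK ansatz* as a definition [DS, She]. The first of the questions closing Sheffield's quantum zipper paper [She] asks for its justification: do surfaces weighted by matter partition functions really become LQG, and what happens when the matter consists of free fields?

Convergence is now known for several planar maps with special combinatorial structure [HS, HY, OAI]. For general powers of the determinant it is open [APPS, Question 7.1]. In the continuum, Ang, Park, Pfeffer and Sheffield [APPS], and recently Park [Par], showed that a determinant weight shifts $\mathbf c$ as predicted. They use the determinant of a finite-dimensional projection of the field, chosen in a fixed coordinate system, so that the Polyakov–Alvarez formula makes the weight Gaussian. The problem of using the determinant of the LQG surface *itself* is raised in [Ber]. That weight is highly nonlinear, and even the Gaussian nature of the outcome is unclear.

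We solve a form of this problem when $\mathbf c$ is sufficiently negative. Roughly speaking, the argument is as follows. Reflection positivity and coordinate invariance force every scaling limit to be a multiple of the GFF. Any discrepancy between that multiple and the DDK value is measured by the central charge $c^\perp$ of a positive representation of the Virasoro algebra. By the unitarity gap of Friedan, Qiu and Shenker [FQS], $c^\perp$ is either zero or at least $1/2$. An approximate calculation giving $c^\perp\le1/4$ therefore yields an exact answer.

### 1.2 Weighted surfaces from the Gaussian free field

Fix an integer $N\ge1$ and a small $\gamma>0$, and let $Q=2/\gamma+\gamma/2$. On a flat rectangular torus $\mathbb T$, let $\Phi=(\phi,X)\in\mathbb R\times\mathbb R^N$ consist of independent GFFs with covariance $-\log|z-w|+O(1)$. Give the vector of means $\bar\Phi=(\bar\phi,\bar X)$ Lebesgue measure, and call the resulting measure $\mathcal M$. Write $\Phi_\epsilon=\rho_\epsilon*\Phi$, where $\rho$ is a smooth, radial, compactly supported probability density with $\iint\rho(z)\rho(w)\log|z-w|=0$.

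Let $\mathcal U$ be the space of functions of $(y,x)\in\mathbb R\times\mathbb R^N$ spanned by
$$e^{\gamma y},\qquad e^{\gamma y}x_i,\qquad \mathsf o(y,x)=e^{\gamma y}\Big(|x|^2+\frac{Ny}{Q-\gamma}\Big).$$
It is closed under translation and differentiation, and it is annihilated by
$$\mathcal L=\tfrac12\Delta-Q\partial_y+2 .$$
For $u\in\mathcal U$ and bounded $g$, define
$$[u](g)=\lim_{\epsilon\to0}\int g(z)\,\epsilon^{-2}u\big(\phi_\epsilon(z)+Q\log\epsilon,\,X_\epsilon(z)\big)\,dz. \tag{1.2}$$
Then $\mu=[e^{\gamma y}]$ is the LQG area measure. Like $\mu$, each $[u]$ is covariant under the coordinate changes $\phi\mapsto\phi\circ f+Q\log|f'|$, $X\mapsto X\circ f$.

Put $u_\Lambda=\mathsf o+\Lambda e^{\gamma y}$ and $I=I_\Lambda=[u_\Lambda](1)$. We study
$$\exp\Big(-I_\Lambda+\int_{\mathbb T}\phi(z)\,dz\Big)\,\mathcal M \tag{1.3}$$
on the $L\times L$ torus, with $L$ a power of two. Integrating out $X$ produces the determinant, and the linear term fixes the additive constant of $\phi$; see Section 2. When (1.3) is finite we normalize it to a probability measure $P_{\Lambda,L}$.

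### 1.3 Theorem statements

For each $N$ there is $\gamma_0>0$ such that the following hold for all $\gamma\in(0,\gamma_0)$.

**Theorem 1.1 (critical point).** *There is $\Lambda_c\in\mathbb R$ such that (1.3) is finite for all large $L$ if $\Lambda>\Lambda_c$, and for no $L$ if $\Lambda<\Lambda_c$. For $\Lambda>\Lambda_c$ the limit*
$$\ell(\Lambda)=\lim_{L\to\infty}\exp(-E_{\Lambda,L}\,\bar\phi/Q)$$
*exists and is positive. Moreover $\ell(\Lambda)\to0$ as $\Lambda\downarrow\Lambda_c$.*

One should think of $\ell$ as the typical Euclidean size of the cutoff. Let $P_\Lambda$ be any subsequential limit, as $L\to\infty$, of the law of $\phi$. Tightness is proved in Section 4.

**Theorem 1.2 (DDK).** *Let $\Lambda_n\downarrow\Lambda_c$, and let $r_n\to0$ satisfy*
$$\frac{\log(r_n/\ell(\Lambda_n))}{\sqrt{\log(1/r_n)}}\to\infty. \tag{1.4}$$
*Define $Q'>0$ by*
$$Q'^2=Q^2+\frac N6 .$$
*Then under $P_{\Lambda_n}$, modulo additive constants,*
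$$\frac{\phi(r_n\,\cdot)}{Q}\longrightarrow\frac{h}{Q'},$$
*where $h$ is the whole-plane GFF. The convergence holds in law and for all moments of smooth pairings.*

Both sides transform as the logarithm of a conformal factor. By (1.1), the theorem says that the weighted surface is locally LQG of central charge $\mathbf c-N$. Condition (1.4) holds, for example, if $\ell^{1-\delta}\le r\ll1$ for a fixed $\delta>0$.

The formula is exact at each fixed $\gamma<\gamma_0$, but the result has limits. It concerns the local field, and we do not prove convergence of the area measure or the metric. It does not cover $\gamma=\sqrt{8/3}$, and it does not settle the question for planar maps.

### 1.4 Organization

Section 2 gives the interpretation. Section 3 constructs the model, and Section 4 proves Theorem 1.1. Section 5 introduces the stress tensor. Section 6 uses it to show that scaling limits are free fields with $c^\perp\in\{0\}\cup[1/2,\infty)$. Section 7 bounds $c^\perp$ and proves Theorem 1.2. Section 8 lists questions.

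## 2 Geometric interpretation

This section is not used in the proofs. If $\mu$ were smooth, with positive Laplacian $\Delta_\mu$, then integrating $\exp(-\int|X|^2d\mu)$ over $X$ would give
$$\mu(\mathbb T)^{-N/2}\left(\frac{\det'\Delta_\mu}{\det'(\Delta_\mu+4\pi)}\right)^{N/2}.$$
This is the Pauli–Villars regularization of $(\det\Delta_\mu)^{N/2}$. Small eigenvalues receive the full weight, and large ones almost none. The remaining logarithmic divergence is removed covariantly by the term $ye^{\gamma y}$ in $\mathsf o$. That term is the Mabuchi functional of [FKZ], constructed for LQG in [LRV].

The determinant contributes a free energy proportional to area. Tuning $\Lambda$ to $\Lambda_c$ cancels it, as one tunes the weight per face of a planar map. The linear term in (1.3) acts at Euclidean distances of order one and is invisible at scale $r\ll1$. Below the cutoff scale one still sees the original $\gamma$-LQG. Theorem 1.2 describes the window in between.

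That massive matter should transfer its central charge to the Liouville field is an old expectation in physics [Sch, HSw]. Our use of positivity is in the spirit of Zamolodchikov's $c$-theorem [Zam].

## 3 The weighted field on a torus

Constants $C$ may depend on $N$. They are independent of small $\gamma$ unless written $C_\gamma$.

For fixed $\bar\Phi$, the moments of (1.2) are integrals of $\prod|z_i-z_j|^{-\gamma^2}$ times powers of logarithms. So (1.2) converges in any prescribed $L^p$ once $\gamma$ is small. The limit is local and gives no mass to lines. We allow the coefficients of $u$ to be bounded functions of $z$.

Under (1.3), given $\phi$, the components of $X$ are independent centered Gaussian fields with precision form
$$f\mapsto\frac1{2\pi}\int|\nabla f|^2+2\int f^2d\mu. \tag{3.1}$$
In particular their mean-zero pairings have at most the GFF variance.

**Lemma 3.1.** *There is $\Lambda_1=\Lambda_1(N)$ with the following property. Let $u=\alpha\,\mathsf o+e^{\gamma y}(b\cdot x+d)$, where $\frac12\le\alpha(z)\le2$, $|b(z)|\le1$ and $d(z)\ge\Lambda_1-1$. If $\log\varpi$ is Lipschitz and $n\ge1$, then*
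$$\int\varpi(\bar\Phi)\,e^{-[u](1)}d\mathcal M\le C\int\varpi(y,x)\big(1+e^{\gamma y}(1+|x|^2)\big)^{-n}dy\,dx,$$
*where $C$ depends also on $\mathbb T$, $n$ and the Lipschitz constant.*

*Proof.* Take a smooth, radial, compactly supported, positive definite $k\ge0$ with $k(0)=1$. The Fourier transform of $\int_{t_0}^\infty k(e^tz)dt$ is at most $2\pi/|p|^2$, and the difference decays rapidly. Hence $\Phi$ is the limit of a martingale $(\Phi^t)_{t\ge t_0}$ of smooth fields with covariation $k(e^t(z-w))dt$. Its initial value is a Lebesgue constant plus a smooth Gaussian field. After a fixed dilation of $k$,
$$[u](1)=\lim_{t\to\infty}\int e^{2t}u(\phi^t-Qt,X^t)\,dz.$$
By Itô's formula and Young's inequality, $\exp(-\int e^{2t}w(\phi^t-Qt,X^t)dz)$ is a supermartingale whenever, for each $z$,
$$\mathcal Lw\ge k_1|\nabla w|^2,\qquad k_1=\tfrac12\|k\|_1. \tag{3.2}$$

We construct such a $w$ below $2u$. Put $Y=\gamma y$ and $\kappa=N/(2-\gamma^2/2)$. After bounded shifts of $Y$ and $x$,
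$$2u\ge u_*:=e^YS,\qquad S=|x|^2+\kappa Y+\Lambda_0,$$
where $\Lambda_0$ is large if $\Lambda_1$ is. Then $u_*\ge e^Y(1+|x|^2)-\frac12$. Let $\chi(Y)\ge0$ be smooth, equal to $e^{3Y/2}$ for $Y\le0$ and constant for $Y\ge1$. Set $w=\log(1+u_*)-\delta\chi\le u_*$.

We have $\mathcal Lu_*=0$, and $\log(1+v)-\frac v{1+v}\ge\frac{v^2}{8(1+v)^2}$ for $v\ge-\frac12$. Therefore
$$\mathcal Lw-k_1|\nabla w|^2\ge\frac{u_*^2/4-(2k_1+1)|\nabla u_*|^2}{(1+u_*)^2}-\delta\mathcal L\chi-2k_1\delta^2|\nabla\chi|^2.$$
Since $|\nabla u_*|^2=e^{2Y}\big(\gamma^2(S+\kappa)^2+4(S-\kappa Y-\Lambda_0)\big)$, the numerator is at least
$$e^{2Y}\big(S^2/8+4(2k_1+1)(\kappa Y+\Lambda_0)-C\big).$$
For $Y\ge0$ the fraction is thus at least $1/32$. For $Y\le0$ it is at least $-o(1)\chi$ as $\Lambda_0\to\infty$, while $\mathcal L\chi=(-1+3\gamma^2/8)\chi$. Choosing first $\delta$ small and then $\Lambda_0$ large gives (3.2).

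Fatou's lemma now bounds $E[e^{-2[u](1)}\mid\Phi^{t_0}]$ by the initial value of the supermartingale. Separate $\varpi$ by conditional Cauchy–Schwarz, take $e^{2t_0}|\mathbb T|\ge2n$, and apply Jensen's inequality to the average over $z$. $\square$

Let $Z_\Lambda(\mathbb T,s)=\int e^{-I_\Lambda+s\int\phi}d\mathcal M$. By Lemma 3.1 it is finite if $\Lambda\ge\Lambda_1-1$ and $s|\mathbb T|\ge1$. We say that the parameters *have room* if $s|\mathbb T|\ge1$ and $Z_{\Lambda'}(\mathbb T,s)<\infty$ for some $\Lambda'<\Lambda$.

**Lemma 3.2.** *Suppose the parameters have room. For some $\delta>0$, the expectation of*
$$e^{-[u](1)}\big(e^{|\bar\phi|}(1+|\bar X|)\big)^\delta$$
*under the normalized measure is bounded over all $u$ with coefficients bounded by $\delta$. Also, $\|[u]\|_{H^{-1}}$ has moments of all orders for every $u\in\mathcal U$.*

*Proof.* Write $u_\Lambda+u=(1-\theta)u_{\Lambda'}+\theta u''$. If $\theta$ is small and $\delta\ll\theta$, then Lemma 3.1 applies to $u''$. Hölder's inequality, with $\varpi=e^{s|\mathbb T|y+|y|/2}(1+|x|)$, gives the first claim.

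Let $g_{j,i}$ be a compactly supported $C^2$ wavelet basis, normalized in the supremum norm, and put $S_j=\sum_i[u](g_{j,i})^2$. Then $\|[u]\|_{H^{-1}}^2\asymp\sum_jS_j$. The functions $\sum_i\pm g_{j,i}$ are uniformly bounded. So the first claim and Khintchine's inequality bound $S_j$ in every $L^p$, uniformly in $j$.

Let $\mathcal M^*$ be the probability measure proportional to $e^{-|\bar\phi|}(1+|\bar X|)^{-N-1}\mathcal M$. Under $\mathcal M^*$,
$$E[S_j\mid\bar\Phi]\le C_\gamma2^{-j}(1+e^{\gamma\bar\phi})^C(1+|\bar X|)^4,$$
so $\mathcal M^*(S_j>2^{-j/2})$ decays exponentially. By the first claim, our measure has an $L^{1+\delta'}$ density with respect to $\mathcal M^*$ for some $\delta'>0$, so the same decay holds for it. Thus $\sum_j\|S_j\|_p<\infty$. $\square$

## 4 Reflections and the critical point

### 4.1 Chessboards and pressure

By the Markov property of the GFF, our measures are *reflection positive*. That is, $E[F\,\theta F]\ge0$ when $F$ depends on one half of the torus and $\theta$ is the horizontal or vertical reflection combined with complex conjugation.

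This implies the *chessboard estimate* [FILS]. Tile the torus by $n$ squares, an even number in each direction, and let $W_B\ge0$ depend on the field in the square $B$. Then $E\prod_BW_B\le\prod_B(E\,W_B^*)^{1/n}$, where $W_B^*$ is the product of the $n$ reflected copies of $W_B$.

We also use transfer operators [GJ]. On a cylinder of circumference $L$, the Fourier modes of $\Phi$ are independent Ornstein–Uhlenbeck processes, except for the zero modes, which are Brownian motions. Weighting their transition density by a functional of a slab gives a kernel $\mathsf K$. By Mehler's formula, the $\mathcal M$-integral of the functional on the $L\times L'$ torus is $\operatorname{Tr}\mathsf K/\mathcal N(L'/L)$, where
$$\mathcal N(t)=\Big(\mathrm{const}\cdot t^{-1/2}\prod_{j\ge1}(1-e^{-2\pi jt})^{-2}\Big)^{N+1}.$$
The function $\mathcal N$ is decreasing, and $\mathcal N(1/m)\le e^{Cm}$ and $\mathcal N(m)\ge e^{-Cm}$ for $m\ge1$.

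If the functional is the product of a functional of half the slab and its reflection, then $\mathsf K$ is positive semidefinite. Hence $\operatorname{Tr}\mathsf K^m\le(\operatorname{Tr}\mathsf K)^m$. Using this in both directions gives the following.

**Lemma 4.1.** *Let $W\ge0$ depend on a square of side $L/2$, and let $\zeta(m,m')=\int W^*d\mathcal M$ on the $mL\times m'L$ torus. Then $\zeta(m,m')\le(C\zeta(1,1))^{mm'}$.*

Write $p_{L,L'}(s)=(LL')^{-1}\log Z_\Lambda(\mathbb T,s)$ and $p_L=p_{L,L}$. For a set $S$ of dyadic squares of equal size, we obtain
$$E_{\Lambda,L}\prod_{B\in S}W_B\le\prod_{B\in S}(C\zeta_B)^{1/4}e^{-p_L(1)|B|}, \tag{4.1}$$
where $\zeta_B=\int W_B^*\,e^{-I+\int\phi}d\mathcal M$ on the torus made of four copies of $B$.

Coordinate invariance under dilations gives, for real $L$ and $\lambda$,
$$p_L(s)=\lambda^{-2}p_{L/\lambda}(\lambda^2s)-Qs\log\lambda. \tag{4.2}$$
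Lemma 4.1 gives $p_{mL}(1)\le p_L(1)+C/L^2$. By (4.2) and convexity in $s$, we can interpolate between consecutive values of $m$ with an error tending to zero. So $p=\lim_Lp_L$ exists, and
$$p(s)=\tfrac Q2\,s\log s+s\,p(1). \tag{4.3}$$
In the same way, for $L\ge1$,
$$p_L(s)\le\tfrac Q2\,s\log s+s\,(p_L(1)+C_\gamma)\qquad(s\ge1). \tag{4.4}$$

For a lower bound, apply Jensen's inequality relative to the free field of mass one. Its relative entropy per unit area is bounded when $L,L'\ge1$. Under it, $E\phi=0$, $E\mu$ has density $1+O(\gamma^2)$, and $E[\mathsf o]$ has bounded density. Thus, for all $s>0$,
$$p_{L,L'}(s)\ge-C\ \text{ if }\Lambda\le\Lambda_1,\qquad p_{L,L'}(s)\ge1\ \text{ if }\Lambda\le-C. \tag{4.5}$$
Let $\Lambda_c(L)$ be the infimum of those $\Lambda$ for which (1.3) is finite, and let $\Lambda_c=\inf_L\Lambda_c(L)$. Letting $s\to0$ in (4.3) and (4.5) shows that $-C\le\Lambda_c<\Lambda_1$.

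### 4.2 Gaussian domination

The next bound extends the Gaussian domination of Fröhlich, Simon and Spencer [FSS] by a pressure term.

**Proposition 4.2.** *Consider (1.3) on an $L\times L'$ torus with dyadic sides. Let $J$ be an $L^2$ vector field and $\beta$ a bounded function. If the parameters have room for $s=1$ and for all values of $1+\beta$, then*
$$E\exp\Big(\int J\cdot\nabla\phi+\int\beta\phi\Big)\le\exp\Big(\pi\int|J|^2+\int\big[p_{L,L'}(1+\beta(z))-p_{L,L'}(1)\big]dz\Big).$$

*Proof.* By approximation, take $J$ and $\beta$ to be dyadic step functions. Apply the chessboard estimate with squares of side $\epsilon\to0$. The reflected copies of the factor from one square multiply to $\exp(\int\nabla f\cdot\nabla\phi+\beta\int\phi)$. Here $f$ is a sum of two zigzag functions, with $|\nabla f|=|J|$ and $\|f\|_\infty=O(\epsilon)$.

The Cameron–Martin shift by $2\pi f$ replaces the first term by $\pi LL'|J|^2$. It changes the coefficients of $u_\Lambda$ by $O(\epsilon)$. By Lemma 3.2 and Hölder's inequality, this increases the partition function by a factor of at most $1+o(1)$. $\square$

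In particular the laws of $\phi$ are tight as $L\to\infty$. By (4.3), the mean converges to $p(1)+Q/2$. Writing $\mathring\phi=\phi-E\phi$, we have under $P_\Lambda$, uniformly in $\Lambda$,
$$Ee^{\int J\cdot\nabla\phi}\le e^{\pi\|J\|_2^2},\qquad Ee^{\mathring\phi(g)}\le e^{C_\gamma\|g\|_2^2}\quad(|g|\le\tfrac12). \tag{4.6}$$

For a dyadic square $B$ of side $\epsilon$, let $\hat B$ be its parent and $\phi_B$ the average of $\phi$ over it. Its *level* is
$$y_B=\phi_B/Q+\log\epsilon .$$
We will use two kinds of vector field.

First, $\phi_B-\phi_{\hat B}=\int J_B\cdot\nabla\phi$, with $J_B$ supported in $\hat B$ and $|J_B|\le C/\epsilon$. Overlapping fields $j$ generations apart have inner product $O(2^{-j})$. Summing over ancestors gives, for any finite set $S$,
$$\Big\|\sum_{B\in S}q_BJ_B\Big\|_2^2\le C|S|\max q_B^2. \tag{4.7}$$

Second, for $z\in B$ and small $\eta$, we have $\phi_\eta(z)-\phi_B=\int J\cdot\nabla\phi$, with $J$ supported in $B$ and
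$$\pi\|J\|_2^2\le\tfrac12\log\frac\epsilon\eta+C\log\frac{\epsilon}{\operatorname{dist}(z,\partial B)},\qquad\|J\|_1\le C\epsilon. \tag{4.8}$$
To construct it, use the radial flow out to distance $\operatorname{dist}(z,\partial B)$, and then a chain of doubling squares. For small $\gamma$, Proposition 4.2 and Fatou's lemma give, for disjoint squares,
$$E\prod_{B\in S}\mu(B)e^{-\gamma Qy_B}\le C^{|S|}. \tag{4.9}$$

### 4.3 The transition is continuous

**Lemma 4.3.** *If $\Lambda_c(L)<\Lambda\le\Lambda_1$ and $p_L(1)\le p_0$, then $E\mu(\mathbb T)^n\le A^nn!$, where $A$ depends only on $N,\gamma,L,p_0$.*

*Proof.* Take $n\ge2$ distinct points $z_i$. Let $\mathcal T$ be the tree of dyadic squares containing at least two of them, rooted at $\mathbb T$. Let $B_i$ be the largest square containing only $z_i$.

Put $q_{B_i}=\gamma$, $q_B=2\gamma$ for the non-root $B\in\mathcal T$, and $q_{\mathbb T}=0$. For $B\in\mathcal T$, let $d_B$ be the sum of $q$ over its children, minus $q_B$. Then $d_B\in\{0,\gamma,\dots,8\gamma\}$, $\sum d_B=\gamma n$, and
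$$\gamma\sum_i\phi_{B_i}=\sum_Bq_B(\phi_B-\phi_{\hat B})+\int\beta\phi,\qquad\beta=\sum_Bd_B\frac{1_B}{|B|}.$$
At each point the nonzero terms of $\beta$ grow geometrically, up to a factor of $8$. Therefore
$$\int(1+\beta)\log(1+\beta)\le\sum_Bd_B\log\frac1{|B|}+O(n).$$

Apply Proposition 4.2 with (4.4), (4.5), (4.7) and (4.8). The cross terms between the two kinds of vector field are $O(n)$, by the $L^1$ bound in (4.8). The contribution of the configurations with given $\mathcal T$ and $(B_i)$ is at most
$$A^ne^{C\gamma^2|\mathcal T|}\prod_i|B_i|^{\gamma Q/2}\prod_B|B|^{-Qd_B/2}
=A^ne^{C\gamma^2|\mathcal T|}\prod_B2^{-Qq_B}.$$
The last product is at most $16^{1-|\mathcal T|}$, because $\gamma Q\ge2$. There are at most $10^m$ trees of size $m$. For each there are at most $n!\binom{4m}n\le n!\,100^n(1.01)^{4m}$ choices of $(B_i)$. The sum over $m$ converges when $\gamma$ is small. $\square$

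**Proof of Theorem 1.1.** It remains to show that $p(1)\to\infty$ as $\Lambda\downarrow\Lambda_c$. Suppose instead that $p(1)\le p_0$ for all $\Lambda>\Lambda_c$, with $p_0\ge0$. We claim that for one large $L$ and all $\Lambda\in(\Lambda_c(L),\Lambda_1]$,
$$p_L(1)\le p_0+1\quad\Longrightarrow\quad p_L(1)\le p_0+\tfrac12. \tag{4.10}$$

Assume the left side. On each $L\times L'$ torus with $L'\ge L$, Proposition 4.2 and (4.8) bound the density of $E\mu$ by $C\exp(p_{L,L'}(1+\gamma)-p_{L,L'}(1))$. By Lemma 4.1, (4.4) and (4.5), this is at most a constant $A=A(\gamma,p_0)$.

Raise $\Lambda$ to $\Lambda_1$ on a strip of width one and length $L$. By Jensen's inequality this lowers $\log Z$ by at most $CAL$. Let $\mathsf K$ and $\mathsf K_1$ be the kernels of such a strip at $\Lambda$ and $\Lambda_1$. Then
$$\operatorname{Tr}(\mathsf K^{L-1}\mathsf K_1)\le\|\mathsf K\|^{L-1}\operatorname{Tr}\mathsf K_1,\qquad\|\mathsf K\|^{L'}\le\operatorname{Tr}\mathsf K^{L'},$$
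and $\operatorname{Tr}\mathsf K_1\le e^{C_\gamma L}$ by Lemmas 3.1 and 4.1. Hence
$$p_L(1)\le(1-1/L)\,p_{L,L'}(1)+A'/L,$$
with $A'=A'(\gamma,p_0)$. The same argument in the other direction gives $p_{L,L'}(1)\le(1-1/L)p_{L'}(1)+A'/L$. Letting $L'\to\infty$ proves (4.10).

For large $L$ we have $p_L(1)<p_0+1$ at $\Lambda_1$. By continuity in $\Lambda$ and (4.10), this persists down to $\Lambda_c(L)$. Lemma 4.3 then gives an exponential moment of $\mu(\mathbb T)$, uniformly on that interval. So (1.3) is finite for some $\Lambda<\Lambda_c(L)$, a contradiction. $\square$

## 5 The stress tensor

### 5.1 Ward identities

Coordinate invariance is expressed through the stress tensor $T=Q\partial^2\phi-\partial\Phi\cdot\partial\Phi$, where $\partial=\partial_z$. It is not a random distribution, so we first treat it formally.

A *word* is an expression $\mathcal X=T(f_1)\cdots T(f_n)F$. Here the $f_j\in C_c^\infty$ have disjoint supports, $F$ is a polynomial in smooth pairings of $\phi$, and $n\le6$. For a smooth complex function $v$, define a derivation by
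$$D_v\phi=v\,\partial\phi+\tfrac Q2\partial v,\qquad D_vX=v\,\partial X,$$
$$D_vT(f)=T(f\,\partial v-v\,\partial f)+\frac{c_T}{12}\int f\,\partial^3v,\qquad c_T=1+6Q^2+N.$$

Under $\mathcal M$, a product of mollified $T$'s has a limiting pairing with every smooth functional of a mollified field that has polynomially bounded derivatives and compact support in $\bar\Phi$. These pairings satisfy the free-field Ward identity: *inserting $T(f)$, with $f=-\bar\partial v/\pi$ supported away from the $f_j$, is the same as applying $D_v$ to the other factors.* This is a standard local Wick calculation [KM], based on $T(f)=\int(-\Delta\Phi/2\pi)\cdot D_v\Phi$.

To turn words into random variables, fix $\eta$ much smaller than the distances between the supports. The function $\Gamma=-\log|\cdot|+\rho_\eta*\log|\cdot|$ is radial and supported within $C\eta$ of the origin. It satisfies $\Phi=\Phi_\eta+\Gamma*(-\Delta\Phi/2\pi)$. Gaussian integration by parts therefore replaces $T(f)$ by the local operator
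$$\mathcal T_f=\int f(z)\big(Q\,\partial\mathcal A_\phi(z)-\mathcal A(z)\cdot\mathcal A(z)\big)dz,\qquad\mathcal A(z)=\partial\Phi_\eta(z)+\nabla_z,$$
where $\nabla_z$ differentiates each component of the field in the direction $\partial\Gamma(z-\cdot)$. Contractions at the same point vanish by rotational symmetry. Define
$$[\mathcal X]=e^{I}\,\mathcal T_{f_1}\cdots\mathcal T_{f_n}(Fe^{-I}).$$
Since $\int\partial\Gamma=0$, the linear term in (1.3) does not enter. Explicitly, $[\mathcal X]$ is a polynomial in pairings of $\phi$ and of
$$\mathbf A=\partial\Phi_\eta-\partial\Gamma*[\nabla u_\Lambda],\qquad
\mathbf T=Q\,\partial\mathbf A_\phi-\mathbf A\cdot\mathbf A+\mathrm{p.v.}(\partial\Gamma)^2*[\Delta u_\Lambda].$$
By Lemma 3.2, these pairings and the local $L^2$ norms of $\mathbf A$ have all moments. By (4.1), the moments are bounded uniformly in large $L$, for fixed $\Lambda>\Lambda_c$.

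**Lemma 5.1.** *Let $v\in C_c^\infty$ and $f=-\bar\partial v/\pi$, and let $T(f)\mathcal X$ be a word. Let $G$ be a bounded function of the field at distance more than $C\eta$ from the supports of $v$ and the $f_j$. Then under $P_{\Lambda,L}$,*
$$E\big([T(f)\mathcal X]\,G\big)=E\big([D_v\mathcal X-\phi(\partial v)\mathcal X]\,G\big).$$

*Proof.* We may take $G$ to be a smooth cylinder function. Let $I_\epsilon$ be the approximation (1.2) of $I$, and let $\chi$ be a smooth cutoff. Apply the free-field identity to
$$F\,G\,\chi(I_\epsilon/R)\,\chi(|\bar\Phi|/R)\,e^{-I_\epsilon+\int\phi}.$$
The term $-\phi(\partial v)$ is $D_v\int\phi$. We must show that $D_vI_\epsilon$ does not contribute.

Write $u=u_\Lambda$ and
$$C_\epsilon(z)=\int\rho_\epsilon(z-w)\,(v(w)-v(z))\,\partial\Phi(w)\,dw.$$
Each component of $C_\epsilon(z)$ has covariance $-\partial v(z)/4+O(\epsilon)$ with the same component of $\Phi_\epsilon(z)$. Integrating the transport term by parts gives
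$$D_vI_\epsilon=\int\epsilon^{-2}\,\partial v\,\Big(-u+\frac Q2\partial_yu-\frac14\Delta u\Big)dz+R_\epsilon .$$
The bracket is $-\frac12\mathcal Lu=0$. Up to terms with a factor $O(\epsilon)$, the remainder $R_\epsilon$ is $\int\epsilon^{-2}\nabla u\cdot C_\epsilon$ with the contraction at the same point removed.

Every term in the Gaussian formula for $E|R_\epsilon|^2$ contains a covariance of $C_\epsilon(z)$ with a field at the other point $z'$. Such a covariance is $O(\epsilon/(\epsilon+|z-z'|))$. So $R_\epsilon\to0$ in $L^2$ at a polynomial rate. Its $L^p$ norms are $O(\epsilon^{-Cp\gamma^2})$, so it converges in any prescribed $L^p$ when $\gamma$ is small.

The same holds for the derivatives of $R_\epsilon$ produced by $\mathcal T_{f_j}$. Those falling on $\nabla u$ preserve the structure just used. For the others,
$$|\nabla_zC_\epsilon(w)|\le\frac{C\epsilon}{(\epsilon+|z-w|)^2},$$
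which has integral $O(\epsilon|\log\epsilon|)$. The only borderline kernel is
$$\int f_j(z)\,\nabla_zC_\epsilon(w)\,(\rho_\epsilon*\partial\Gamma)(z-w)\,dz.$$
Because $v$ is holomorphic near the support of $f_j$, the leading part of its integrand has angular dependence $e^{-2i\arg(z-w)}$. So this kernel is also $O(\epsilon|\log\epsilon|)$.

The corresponding derivatives of $I_\epsilon$ converge in $L^p$ to those of $I$. The weight is bounded for fixed $R$, so we may let $\epsilon\to0$. Then let $R\to\infty$, using Lemma 3.2 and dominated convergence. $\square$

### 5.2 Passing to the limit

Let $\Lambda_n\downarrow\Lambda_c$ and $r_n\to0$. By (4.6), along a subsequence $\phi(r_n\cdot)$ converges, modulo constants and with all moments, to a field $\psi$. It is stationary and reflection positive, and it satisfies the first bound in (4.6). On words in $T$ and $\psi$, define $\omega$ recursively by
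$$\omega(F)=EF(\psi),\qquad\omega(T(f)\mathcal X)=\omega(D_v\mathcal X),\qquad v(w)=\int\frac{f(z)}{z-w}\,dz. \tag{5.1}$$

**Proposition 5.2.** *If $\mathcal X$ is a linear combination of words supported in the upper half-plane, each with at most three $T$'s, then $\omega(\theta\mathcal X\cdot\mathcal X)\ge0$.*

*Proof.* Fix $\Lambda$ and $\eta\ll r$, and take an infinite-volume limit of $(\phi,\mathbf A,\mathbf T)$. Let $\mathcal I$ be the translation-invariant $\sigma$-field, and put $\langle\mathcal X\rangle=E([\mathcal X]\mid\mathcal I)$.

A real invariant variable $G$ is measurable in every half-plane. Reflection positivity applied to $G-\theta G$ shows that $\theta G=G$. So reflection positivity and Lemma 5.1 both hold conditionally on $\mathcal I$. By (4.6), we may also allow pairings $\mathring\phi(g)$ in which $g$ and its derivatives are $O(|z|^{-2})$.

Take $v$ as in (5.1), and apply Lemma 5.1 to $\chi(|\cdot|/R)v$. This replaces $f$ by $f+f_R$, where $R^2f_R(R\,\cdot)$ converges smoothly to a function on an annulus with integral $-\int f$. By the ergodic theorem, $\mathbf T(f_R)\to-T_\infty\int f$, where $T_\infty=E(\mathbf T\mid\mathcal I)$. The terms in which $\mathcal T_{f_R}$ differentiates $F$ tend to zero. Hence
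$$\langle T(f)\mathcal X\rangle=\langle D_v\mathcal X\rangle+T_\infty\Big(\int f\Big)\langle\mathcal X\rangle-\langle\mathring\phi(\partial v)\mathcal X\rangle. \tag{5.2}$$

Next we bound $T_\infty$. Let $f$ be the $\partial$-derivative of a small radial bump of mass one at $i$. Two applications of (5.2) give
$$0\le\langle\theta T(f)\cdot T(f)\rangle=-\tfrac34T_\infty+E(Y\mid\mathcal I),$$
where $Y$ is a fixed quadratic polynomial in $\mathring\phi$. By (4.6), this bounds $\operatorname{Im}T_\infty$ and the positive part of $\operatorname{Re}T_\infty$ in every $L^p$, uniformly in $\Lambda$ and $\eta$. A quarter turn preserves the law and changes the sign of $T_\infty$. So $T_\infty$ itself is bounded in every $L^p$.

Finally, rescale a word to scale $r$, and use (5.2) to remove all its $T$'s. Each factor $T_\infty$ comes with a factor $r^2$. Each use of the last term in (5.2) leaves a factor $\mathring\phi(g(\cdot/r))+O(r^2)$, and later derivations preserve this form. Such factors tend to zero in every $L^p$ by (4.6). The expectations therefore converge to $\omega$, and positivity passes to the limit. $\square$

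## 6 Scaling limits are free fields

We use the following consequence of reflection positivity [GJ]. If $F$ and $F'$ lie on opposite sides of a reflection line, and $F'$ is moved a distance $t$ away from it, then $E[FF']$ is the Laplace transform in $t$ of a finite complex measure on $[0,\infty)$.

**Lemma 6.1.** *The law of $\psi$ is invariant under dilations and rotations.*

*Proof.* Let $F$ be a real polynomial supported in the lower half-plane, and let $F_y$ be its translate by $-iy$. Write $V_z=\partial T(z)$, smeared against a small radial bump. Expanding $v$ in (5.1) and using stationarity gives
$$\omega(V_zF)=-2z^{-3}E[D_wF]+O(|z|^{-4}),\qquad\omega(\theta V_{iy}\cdot V_{iy})=\mathrm{const}\cdot y^{-6},$$
where $D_w$ is the derivation for $v(w)=w$. By Proposition 5.2 and Cauchy–Schwarz,
$$|\omega(V_{iy}(F_y-F_{y'}))|\le C_\gamma y^{-3}\,E\big[(F_y-F_{y'})\,\theta(F_y-F_{y'})\big]^{1/2}.$$
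The last factor tends to zero as $y,y'\to\infty$, by the Laplace representation. Letting $y'\to\infty$ first gives $\omega(V_{2iy}F)=o(y^{-3})$. Thus $E[D_wF]=0$.

The real and imaginary parts of this identity say that all moments are invariant under dilations and rotations. The moments determine the law, by (4.6). $\square$

The next step is a form of the Jost–Schroer theorem [Poh]. Reflection positivity and rotation invariance are combined for a similar purpose in the six-vertex model in [DKLM].

**Proposition 6.2.** *In law, $\psi=\mathfrak a h$, where $\mathfrak a\in[0,1]$ is a random variable independent of the whole-plane GFF $h$.*

*Proof.* By Lemma 6.1, $\psi$ is reflection positive in every line, and its covariance is a multiple of $-\log|z-w|$. So $E[\psi(\Delta f)\,\theta\psi(\Delta f)]=0$ when $f$ is supported on one side of the line. By Cauchy–Schwarz, $\psi(\Delta f)$ is then orthogonal to every functional of the other side.

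Let $G$ be bounded and translation invariant. We claim that
$$E\Big[G\,\psi(\Delta f)\prod_i\psi(g_i)\Big]=0 \tag{6.1}$$
if the mean-zero test functions $g_i$ vanish on an open disc containing the support of $f$.

Decompose $f$ and the $g_i$ into pieces with very small supports, keeping the pieces of the $g_i$ of mean zero. After a rotation, we may assume that each $g_i$ lies strictly above or strictly below a horizontal strip containing the support of $f$. Let $e$ be a unit vector pointing up and slightly to the right. Translate the upper functions by $te$ and the lower ones by $t'\bar e$.

The expectation is analytic in each of $t,t'>0$, and continuous at zero, by the Laplace representation. It vanishes when both are large, since all the $g_i$ then lie to the right of $f$. This proves (6.1).

Now let the $g_i$ be arbitrary. For each $z$, choose a smooth vector field $J_i^z$ with
$$\operatorname{div}J_i^z=g_i,\qquad J_i^z(w)=\tfrac12g_i(z)(w-z)+O(|w-z|^2).$$
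Let $\chi$ be a cutoff equal to one on a disc containing the support of $\rho$, and put $g_i^z=\operatorname{div}\big(\chi(\frac{\cdot-z}\epsilon)J_i^z\big)$. In every $L^p$,
$$\psi(g_i^z)=O(\epsilon^2),\qquad\psi(\Delta\rho_\epsilon(\cdot-z))=O(\epsilon^{-2}).$$

Replace $f$ by $\int f(z)\rho_\epsilon(\cdot-z)dz$, write $g_i=g_i^z+(g_i-g_i^z)$, and expand. The term with no factor $g_i^z$ vanishes by (6.1). The terms with two or more such factors are $O(\epsilon^2)$. Therefore
$$E\Big[G\,\psi\big(-\tfrac{\Delta f}{2\pi}\big)\prod_i\psi(g_i)\Big]=\sum_jE\Big[G\int fg_j\,q_\epsilon\,dz\prod_{i\ne j}\psi(g_i)\Big]+o(1),$$
where
$$q_\epsilon(z)=\psi\big(-\tfrac1{2\pi}\Delta\rho_\epsilon(\cdot-z)\big)\,\psi\big(g_0(\tfrac{\cdot-z}\epsilon)\big),\qquad g_0=\operatorname{div}(\chi w/2).$$

The stationary field $q_\epsilon$ has the law of $q_1(\cdot/\epsilon)$. By the ergodic theorem we may replace it in the integral by its conditional mean given the invariant $\sigma$-field. Let $\mathfrak a^2$ be a weak $L^2$ limit of these conditional means.

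The resulting identity is the Wick recursion. It shows that, given the invariant $\sigma$-field, $\psi(-\Delta f/2\pi)$ is centered Gaussian with variance $\mathfrak a^2(2\pi)^{-1}\int|\nabla f|^2$. By (4.6), these pairings determine $\psi$, and $\mathfrak a\le1$. $\square$

**Proposition 6.3.** *Almost surely $\mathfrak a>0$, and*
$$c^\perp:=N+6Q^2-6Q^2/\mathfrak a^2\in\{0\}\cup[\tfrac12,\infty).$$

*Proof.* Let $\omega_a$ be defined by (5.1) for the field $ah$, so that $\omega=E\omega_{\mathfrak a}$. Insert translates of a fixed $\psi(g)^2$, far from each other and from $\mathcal X$. In the limit each contributes a constant times $a^2$. So Proposition 5.2 gives $E[\pi(\mathfrak a^2)^2\omega_{\mathfrak a}(\theta\mathcal X\cdot\mathcal X)]\ge0$ for every real polynomial $\pi$. It follows that $\omega_a$ has the positivity of Proposition 5.2 for almost every $a$.

The value $a=0$ is impossible. It would give $\psi(g)$ norm zero, although $\omega_0(T(f)\psi(g))=\frac Q2\int g\,\partial v$ can be nonzero.

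For $a>0$ we use the coset construction [GKO]. Let $T^\perp$ be a formal field, independent of $h$, with the Virasoro vacuum correlations of central charge $c^\perp$. The field
$$\frac Qa\,\partial^2h-:\!(\partial h)^2\!:+\,T^\perp$$
has central charge $1+6Q^2/a^2+c^\perp=c_T$. Together with $ah$ it satisfies (5.1), so its correlations are given by $\omega_a$.

Solving for $T^\perp$ expresses it as a limit of linear combinations of words, by point splitting. Its correlations are thus reflection positive with up to three insertions on each side. Map the half-plane to the disc and take Laurent coefficients. The standard Hermitian form of the vacuum module is then nonnegative on the span of the vectors $L_{-n_1}\cdots L_{-n_k}|0\rangle$ with $k\le3$ and $n_i\ge2$. These span all levels up to six.

The Gram determinant at level two is $c^\perp/2$. By the Kac determinant formula, the one at level six is a positive multiple of
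$$(c^\perp)^4(5c^\perp+22)^2(7c^\perp+68)(2c^\perp-1).$$
Both must be nonnegative, which is the gap of [FQS]. $\square$

## 7 Fixing the central charge

### 7.1 Overview

So far we have not used the mass of $X$. From now on assume (1.4). Our goal is the following.

**Proposition 7.1.** *For small $\gamma$, almost surely $\ \mathfrak a^2\le1-\dfrac{N-1/4}{6Q^2}$.*

When $\gamma$ is small, the surface is nearly flat at the cutoff scale. There $X$ is nearly an ordinary massive field, and we can calculate. The difficulty is that the cutoff scale is random and ranges over an unbounded number of generations as $n\to\infty$. Section 7.2 deals with this.

We work under $P_{\Lambda_n,L_n}$, with $L_n$ so large that the limit is still $\psi$ and $p_{L_n}(1)\ge0$. "With high probability" refers to $n\to\infty$ at fixed $\gamma$.

### 7.2 Most points are flat

Fix a smooth compactly supported probability density $j$ on $\mathbb R$. Put $j_t(x)=e^tj(e^tx)$, and define the horizontal averages
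$$\sigma_t(z)=Q^{-1}\int\phi(z+x)j_t(x)\,dx.$$

Fix a large integer $K$ and a small $\delta'>0$. Given a dyadic square $B$, rescale it to the unit square and subtract the mean of the field. Let $\mu'$ and $\sigma'_t$ be the area measure and the horizontal averages of the result. Call $B$ *good* if $y_B\in[K,K+1)$ and
$$\|\mu'-\mathrm{Leb}\|_{H^{-1}}+\iint_{t\ge0}e^{-t}\,|e^{2\sigma'_t(z)}-1|\,dt\,dz\le\delta'. \tag{7.1}$$
The integral is over the pairs $(t,z)$ whose averaging segment lies in the square. Call $B$ *bad* if $y_B\in[K,K+1)$ and (7.1) fails.

**Lemma 7.2.** *Given $K,\delta'$ and $\epsilon_1>0$, the following holds for small $\gamma$. For every set $S$ of sufficiently small squares of equal size, $P(\text{all squares of }S\text{ are bad})\le\epsilon_1^{|S|}$.*

*Proof.* Separate the bad squares according to whether $\mu(B)>R$. One of the two classes contains half of $S$, so it suffices to treat each class. By (4.9), the first costs $Ce^{3K}/R$ per square. Fix $R$ large.

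For the second, use (4.1) and rescale the four-square torus to side $2$. On the event in question, the linear term in the weight is at most $1$, because the original squares are small. Since $\Lambda\ge-C$, we also have $e^{-I}\le e^{CR}e^{-[\mathsf o](1)-\Lambda_1\mu(\mathbb T)/2}$.

Under the free field, the left side of (7.1) is $O(\gamma)$ in $L^4$. The mean $\bar\phi$ is confined to an interval of length $Q$. Apply Cauchy–Schwarz with the weights $(1+|\bar X|)^{\pm(N+1)}$, and Lemma 3.1 with $\varpi=e^{-(N+1)\gamma|y|}(1+|x|)^{N+1}$. This gives
$$\zeta_B\le C(K,R,\delta')\,(Q\gamma^4)^{1/2}\gamma^{-1/2}=O(\gamma).\qquad\square$$

**Lemma 7.3.** *Given $K,\delta'$ and a small $\epsilon>0$, the following holds for small $\gamma$. Let $B_0=B_0(n)$ be dyadic squares with side tending to zero and $y_{B_0}\to\infty$ in probability. With high probability, good squares cover all but a fraction $C\epsilon$ of $B_0$, where $C$ is absolute.*

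*Proof.* Put $\xi_B=(\phi_B-\phi_{\hat B})/Q$ for proper descendants of $B_0$, and $\xi_{B_0}=0$. Then $y_B=y_{\hat B}-\log2+\xi_B$. Choose $M\to\infty$ so slowly that $y_{B_0}\ge M^2$ with high probability.

By Proposition 4.2 and (4.7), $E\exp(Q\sum_{\mathcal T}\pm\xi_B)\le e^{C|\mathcal T|}$. A union bound over trees and signs shows that, with high probability, every finite subtree $\mathcal T$ rooted at $B_0$ satisfies
$$\sum_{B\in\mathcal T}|\xi_B|\le\epsilon|\mathcal T|+M. \tag{7.2}$$
In particular a square of generation $t$ has $|y_B-y_{B_0}|\le t+M$. So bad squares occur only in generations $t\ge M^2/2$. By Lemma 7.2 and another union bound, with high probability
$$\text{each rooted subtree }\mathcal T\text{ has at most }\epsilon|\mathcal T|\text{ bad squares in each generation.} \tag{7.3}$$
Indeed, the failure probability in those generations is at most $\sum_{t\ge M^2/2}\sum_{m\ge t}20^m\epsilon_1^{\epsilon m}$.

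The rest is deterministic. Since $Q>2$, the levels tend uniformly to $-\infty$ along generations. Stop at a generation in which all levels are below $K$. Normalize $B_0$ to have area one. For $i\in\mathbb Z$, define:

- $w_i=1+|i-K|$;
- $O(i)$, the sum of the areas of the squares with level in $[i,i+1)$, and $O^*=\sup_iO(i)/w_i<\infty$;
- $S_t(i)$, the set of squares $B$ of generation $t$ such that the interval between $y_B$ and $y_{\hat B}$ meets $[i-1,i+2]$;
- $\mathcal T_t(i)$, the tree spanned by $S_t(i)$, and $\Psi(i)=\sum_t4^{-t}|\mathcal T_t(i)|$.

The sum of $M4^{-t}$ over those $t$ with $S_t(i)\ne\emptyset$ is at most $Cw_i$. This is clear if $w_i\ge M$. Otherwise all such $t$ exceed $M^2/2$, and the sum is $o(1)$.

Decompose $\mathcal T_t(i)$ into disjoint upward paths starting in $S_t(i)$. Call the node at height $m\ge0$ on a path *abrupt* if the sum of $|\xi|$ over the first $m+1$ nodes exceeds $m+1$. The number of abrupt nodes on a path is at most the sum of $|\xi|$ along it. So by (7.2) there are at most $\epsilon|\mathcal T_t(i)|+M$ in all. Every other node at height $m$ has $|y_B-i|\le2m+4$. Consequently
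$$(1-\epsilon)\Psi(i)\le\sum_{m\ge0}4^{-m}\sum_{|i'-i|\le2m+5}O(i')+Cw_i\le C(O^*+1)w_i. \tag{7.4}$$

Let $\Xi(i)$ be the total area of the squares in $\bigcup_tS_t(i)$ with $|\xi_B|>\frac14$. By (7.2), $\Xi(i)\le4\epsilon\Psi(i)+Cw_i$.

Along any branch, the level truncated to $[i-1,i+2]$ decreases by at most $3$ in total. A step with $|\xi_B|\le\frac14$ never increases it, and decreases it by at least $0.4$ if $y_B\in[i,i+1)$. Any other step increases it by at most $3$, and can do so only if it is counted in $\Xi(i)$. Averaging over branches gives $O(i)\le C+C\Xi(i)$.

With (7.4), this yields $O^*\le C+C\epsilon O^*$. Thus $O^*\le C$ and $\Psi(K)\le C$.

By (7.3), the bad squares have total area at most $\epsilon\Psi(K)$. A branch that jumps over $[K,K+1)$ does so with $|\xi_B|>\frac14$. Such branches have area at most $\Xi(K)\le4\epsilon\Psi(K)+o(1)$. Every other branch contains a good square. $\square$

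We now define a smooth version of the cutoff scale. Take $t_0=\log(1/r_n)$ and a very large $t_1=t_1(n)$, and put
$$e^{\tau(z)}=e^{t_0}+\frac2\pi\int_{t_0}^{t_1}\frac{dt}{e^{-t}+e^{t-2\sigma_t(z)}}.$$
This depends only on the horizontal line through $z$. The derivative $\pi_z(t)=\delta\tau(z)/\delta\sigma_t(z)$ is nonnegative and has integral at most $2$. If $\sigma_t\equiv\sigma$ and $[t_0,t_1]=\mathbb R$, then $\tau=\sigma$ and $\int\pi_z=1$.

For $\delta>0$, put
$$d_\sigma(z)=\int_{\sigma-1/\delta}^\infty e^{-|t-\sigma|}\,|e^{2(\sigma_t(z)-\sigma)}-1|\,dt.$$
Call $z\in B_0$ *flat* if there is $\sigma\in[t_0+1/\delta,\,t_1-1/\delta]$, with $e^{-\sigma}\le\delta\cdot\operatorname{side}(B_0)$, such that:

1. in the coordinate $e^\sigma(\cdot-z)$, the measure $\mu$ is within $\delta$ of Lebesgue measure in $H^{-1}$ of the disc of radius $1/\delta$;
2. $d_\sigma(z)\le\delta$ and $\int_{-1/\delta}^{1/\delta}d_\sigma(z+e^{-\sigma}x)\,dx\le\delta$.

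In a good square take $\sigma=\phi_B/Q$. In the new coordinate the square has side $e^{y_B}$, and $\mu$ has approximate density $e^{\gamma^2y_B/2}$. Choose $K$ large, then $\delta'$ small, then $\gamma$ small. By (7.1) and Markov's inequality, all but a fraction $\delta/2$ of a good square is flat. So Lemma 7.3 shows that, with high probability,
$$\text{all but a fraction }\delta\text{ of }B_0\text{ is flat.} \tag{7.5}$$

At a flat point $z$, the following hold with errors tending to zero as $\delta\to0$.

**(a)** $\tau(z)\approx\sigma$ and $\int\pi_z\approx1$. Also $\tau(z+e^{-\sigma}x)\approx\sigma$, in measure on bounded sets of $x$.

Indeed, replacing $\sigma_t$ by $\sigma$ changes the integrand defining $e^{\tau-\sigma}$, and its derivative, by at most $Ce^{-|t-\sigma|}|e^{2(\sigma_t-\sigma)}-1|$. The range $t<\sigma-1/\delta$ contributes $O(e^{-1/\delta})$.

**(b)** Given $\phi$, smooth pairings of $X$ on the horizontal line, in the rescaled coordinate, have approximately the law that they have for the free field of mass $m=\sqrt{4\pi}$.

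To see this, write the variance of $X_i(\nu)$ as the supremum over $f$ of $2\nu(f)$ minus (3.1). Testing with $f\in C_c^\infty$ gives the lower bound. For the upper bound, use
$$\int f^2d\mu\ge2\int fw\,d\mu-\int w^2d\mu\qquad(w\in C_c^\infty).$$
Together with condition 1, this bounds near-maximizers in $H^1_{\rm loc}$ and makes the energy lower semicontinuous along their weak limits.

### 7.3 Conclusion of the proof

We regard the vertical coordinate $s$ as time. Then $\mathfrak a^2$ is an effective diffusivity, and we bound it by a trial corrector, as in the variational principle for reversible processes associated with [KV].

Let $G_s$ be a smooth real functional of the mollified fields on the line at height $s$, with derivatives growing at most polynomially in the fields modulo constants. For smooth $H$ with $H'$ compactly supported, we claim that
$$E\big(H(G_s)-H(G_0)\big)^2\le2\pi s\,E\big[H'(G_0)^2\|\nabla G_0\|^2\big], \tag{7.6}$$
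where the gradient is taken in $L^2$ of the line.

The left side is concave in $s$ by reflection positivity, so it suffices to find its slope at zero. Under the free field, the increment of the line field divided by $\sqrt{2\pi s}$ converges stably to an independent white noise. By absolute continuity this also holds under $P$. Proposition 4.2 and (3.1) give uniform integrability. This proves (7.6).

**Proof of Proposition 7.1.**

*The trial functional.* Fix a nonzero $g\in C_c^\infty(\mathbb R)$ with $\int g=0$. Let $k\in C_c^\infty(\mathbb R)$ and $\vartheta\in C_c^\infty(\mathbb R^N)$, to be chosen below. On a horizontal line put
$$Y_t(x)=\int k_t(x-y)X(y)\,dy,\qquad k_t=e^tk(e^t\cdot).$$

The process $\vartheta(Y_{\tau(x)}(x))$ is bounded and stationary, and $\sum_i|\hat g(2^{-i}p)|^2$ is bounded in $p$. So for some $i\le i_n$, its pairing with $g$ at scale $2^{-i}r_n$ has second moment $O(1/i_n)$. Let $i_n\to\infty$ slowly. At the new scale (1.4) still holds, and by Lemma 6.1 the limit still has the law of $\psi$.

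Use this scale as the unit of length, and define
$$G_s=\int g(x)\Big(\phi(x)-\frac1{4Q}\,\vartheta\big(Y_{\tau(x)}(x)\big)\Big)dx$$
on the line at height $s$. The second term tends to zero in $L^2$. By Proposition 4.2, line pairings of $\phi$ are uniformly approximated by smooth planar pairings. Hence $(G_0,G_s)$ converges in law to $\mathfrak a\,(h_0(g),h_s(g))$, where $h_s$ denotes $h$ on the line at height $s$.

*Its gradient.* We have $\nabla_\phi G=g-\mathsf A/(4Q^2)$ and $\nabla_XG=-\mathsf B/(4Q)$, where
$$\mathsf A(y)=\int g(x)\,\partial_t\vartheta(Y_t(x))\big|_{t=\tau(x)}\int\pi_x(t)\,j_t(y-x)\,dt\,dx,$$
$$\mathsf B(y)=\int g(x)\,\nabla\vartheta\big(Y_{\tau(x)}(x)\big)\,k_{\tau(x)}(x-y)\,dx.$$
Given $\phi$, the variable $\partial_tY_t$ is Gaussian with bounded variance, since $\partial_tk_t$ has mean zero. By duality and the Hardy–Littlewood maximal inequality, $\|\mathsf A\|_2$ has bounded conditional moments, and $\|\mathsf B\|_2+\|\mathsf B\|_4\le C$. Thus
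$$E(\|\nabla G\|^2\mid\phi)=\|g\|^2+\frac1{Q^2}E\Big(-\frac12\int g\mathsf A+\frac1{16}\|\mathsf B\|^2\ \Big|\ \phi\Big)+O(Q^{-4}). \tag{7.7}$$

Consider a line on which the non-flat points near the support of $g$ have small measure. By (a) and (b), $E(\int g\mathsf A\mid\phi)$ is close to $\|g\|^2\alpha_1$, where
$$\alpha_1=\partial_tE\,\vartheta(Y_t(0))\big|_{t=0}$$
is computed for the free field of mass $m$.

Let $\mathsf B_0(y)$ be $\mathsf B(y)$ with $g(x)$ and $\tau(x)$ replaced by $g(y)$ and $\tau(y)$. We compare the two in $L^1$. Pairs $(x,y)$ for which $\tau(x)$ and $\tau(y)$ are close and large contribute little, because $E(|Y_t-Y_{t'}|\mid\phi)\le C|t-t'|$. By (a), the remaining pairs have small mass under both $|g(x)k_{\tau(x)}(x-y)|$ and $|g(y)k_{\tau(y)}(x-y)|$.

So $\mathsf B-\mathsf B_0$ is small in $L^1$, and hence in $L^2$ by the $L^4$ bound. By (b), $E(\|\mathsf B\|^2\mid\phi)$ is close to $\|g\|^2\alpha_2$, where
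$$\alpha_2=E\Big|\int\nabla\vartheta(Y_0(x))\,k(x)\,dx\Big|^2$$
is again computed for the massive field.

*The flat calculation.* On a line, each component of the massive field has spectral measure $dp/(2\sqrt{m^2+p^2})$. Take $\vartheta(x)=|x|^2$ and $k(x)=me^{-mx}1_{x>0}$, so that $|\hat k|^2=m^2/(m^2+p^2)$. Then
$$\alpha_1=N\int\frac{m^2p^2\,dp}{(m^2+p^2)^{5/2}}=\frac{2N}3,\qquad\alpha_2=2N\int\frac{m^4\,dp}{(m^2+p^2)^{5/2}}=\frac{8N}3,$$
and
$$-\frac{\alpha_1}2+\frac{\alpha_2}{16}=-\frac N6.$$
Choose smooth compactly supported $k$ and $\vartheta$ for which this quantity is within $1/100$ of $-N/6$. Then choose $\delta$ small, and finally $\gamma$ small.

*Passing to the limit.* Put $a_1^2=1-(N-\frac14)/(6Q^2)$. Cover the support of $g$ by a row of dyadic squares of height comparable to a small fixed $\lambda$. Their levels tend to infinity in probability, by (1.4) and (4.6). By (7.5) and (7.7), with high probability the average of $E(\|\nabla G_s\|^2\mid\phi)$ over the heights $s$ in this row is at most $a_1^2\|g\|^2$. The required smallness of $\gamma$ does not depend on $\lambda$.

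By stationarity, we may average the right side of (7.6) over these heights. There we may replace $H'(G_s)^2$ by the $\phi$-measurable variable $H'(\int g(x)\phi(x)dx)^2$, taken at height zero. The error is $O(\sqrt\lambda)+o(1)$.

Let $n\to\infty$ and then $\lambda\to0$. Divide (7.6) by $s$ and let $s\to0$. With $Z=h_0(g)$, we obtain
$$E\big[\mathfrak a^2H'(\mathfrak aZ)^2\big]\le a_1^2\,E\big[H'(\mathfrak aZ)^2\big].$$
Since $H'$ is arbitrary, for every real $y$,
$$E\Big[(\mathfrak a^2-a_1^2)\,\mathfrak a^{-1}\exp\Big(-\frac{y^2}{2\mathfrak a^2\operatorname{Var}Z}\Big)\Big]\le0.$$
As $y\to\infty$, the largest values of $\mathfrak a$ dominate. Hence $\mathfrak a\le a_1$ almost surely. $\square$

**Proof of Theorem 1.2.** By Proposition 6.2, every subsequential limit of $\phi(r_n\cdot)$ has the form $\mathfrak ah$. By Proposition 7.1,
$$c^\perp=N-6Q^2\,\frac{1-\mathfrak a^2}{\mathfrak a^2}\le\frac14.$$
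Proposition 6.3 then forces $c^\perp=0$. That is, $Q^2/\mathfrak a^2=Q^2+N/6$, or $\mathfrak a=Q/Q'$, almost surely. So the limit is unique. Moments converge by (4.6). $\square$

## 8 Four questions

1. Does Theorem 1.2 hold for all $\gamma<2$, and in particular for $\gamma=\sqrt{8/3}$? Sections 3 to 6 use small $\gamma$ only for integrability. Section 7 uses it essentially.
2. Does the rescaled area measure converge to the $\gamma'$-LQG measure of $h$, where $2/\gamma'+\gamma'/2=Q'$?
3. What happens for other powers of the determinant? Our use of reflection positivity requires $N$ to be a positive integer. Negative $N$ would give access to the barrier at $\mathbf c=1$.
4. Is there a substitute for reflection positivity for determinant-weighted planar maps?
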